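# Painlevé II representations of the Tracy–Widom laws for all rational β

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let β = 2p/q be any positive rational number. We express the Tracy–Widom β law, the laws of all subsequent edge eigenvalues, and their rank-one spiked versions through the Hastings–McLeod and Ablowitz–Segur solutions u of Painlevé II. The formula uses linear differential systems of sizes p and q whose coefficients are polynomials in x, u and u′. These come from a Lax pair of rank 2q for Painlevé II, which we construct by a Euclidean algorithm. Representations of this kind were previously available only for β = 1, 2, 4, 6.

## 1. Introduction

The soft-edge limit of the β-ensembles is the negative of the spectrum of the stochastic Airy operator $-\partial_r^2+r+\frac{2}{\sqrt\beta}B'_r$ on the half-line, with Dirichlet boundary condition [RRV]. Let $N(s)$ be the number of points above $s$. The Tracy–Widom law is $F_\beta(s)=\mathbb P(N(s)=0)$, and the $k$-th largest point has distribution function $\mathbb P(N(s)<k)$. The boundary condition $f'(0)=\theta f(0)$ gives the rank-one spiked limit [BV]. We write $N(s,\theta)$ for its counting function, so that $N(s)=N(s,+\infty)$.

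For $0\le\lambda\le1$, let $u=u_\lambda$ solve
$$u''=xu+2u^3,\qquad u\sim\sqrt\lambda\,\mathrm{Ai}(x)\quad(x\to+\infty).$$
The case $\lambda=1$ is the Hastings–McLeod solution. Put
$$\tau(x)=\exp\Big(-\int_x^\infty(r-x)u(r)^2\,dr\Big),\qquad \mu(x)=\int_x^\infty u(r)\,dr .$$

### Previous results

Tracy and Widom [TW1, TW2] expressed $F_1,F_2,F_4$ through $u_1$, and treated all edge eigenvalues for β = 2. Dieng [Di] treated all edge eigenvalues for β = 1, 4. His formula for β = 1 can be written
$$\mathbb E\,z^{N(x)}=\tau^{1/2}\Big(\cosh\frac\mu2-\sqrt{\frac{1-z}{1+z}}\,\sinh\frac\mu2\Big),\qquad \lambda=1-z^2. \tag{1.1}$$

Bloemendal and Virág [BV] characterized $F_\beta$ for all β by a PDE, and solved it for β = 2, 4 using the Painlevé II wave functions of Baik and Rains. Rumanov [Ru1] related even β to Calogero–Painlevé systems, without identifying the relevant solution in general. For β = 6 he derived a Painlevé II formula under heuristic assumptions [Ru2]. Grava, Its, Kapaev and Mezzadri [GIKM] proved it conditionally, and Li's preprint [Li] identifies the required auxiliary solution.

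Deift [De, Problem 2] lists explicit formulas for general β as a long-standing open problem, and asks in particular for a rigorous treatment of all even β. Its and Prokhorov [IP] also list the general even case as open.

### The new result

**Theorem 1.** Let $\beta=2p/q$ with $p,q$ coprime positive integers. A finite algorithm (§2 and (4.1)) produces matrices

- $P,Q,C$ over $\mathbb Q[x,u,v]$, of sizes $p\times p$, $q\times q$, $p\times q$;
- $A,B,S$ over $\mathbb Q[x,u,v,w]$, of sizes $2q\times2q$, $2q\times2q$, $p\times 2q$;
- $J$ over $\mathbb Q[x,u,v,w,w^{-1}]$, of size $q\times2q$,

with the following properties. Fix $0<\lambda\le1$ and substitute $u=u_\lambda(x)$, $v=u_\lambda'(x)$.

**(a)** The system $p\eta'=-\eta P$ has exactly one row solution with
$$\eta(x)=(1,0,\dots,0)+O\big(e^{-(2/3-o(1))x^{3/2}}\big)\qquad(x\to+\infty).$$
For each $\ell$ in the space $\mathcal L$ of column solutions of $q\ell'=Q\ell$, the first entry has a limit $\iota(\ell)$ as $x\to+\infty$.

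**(b)** For each $\ell\in\mathcal L$, the pair $q\Psi_w=A\Psi$, $q\Psi_x=B\Psi$ has exactly one solution $\Psi_\ell$ that grows at most polynomially and satisfies $J\Psi_\ell\to\ell$ as $w\to+\infty$. The formula $Z\ell=\lim_{w\to-\infty}J\Psi_\ell$ defines an operator on $\mathcal L$, and $Z^q=(1-\lambda)I$.

**(c)** There is a unique basis $\ell^{(0)},\dots,\ell^{(q-1)}$ of $\mathcal L$ with $\iota(Z^j\ell^{(r)})=\delta_{jr}$ for $0\le j,r<q$. With $x=p^{2/3}s$,
$$\boxed{\ \sum_{k\ge0}(1-\lambda)^k\,\mathbb P\big(N(s)=r+kq\big)=\tau(x)^{1/(pq)}\,\eta(x)\,C(x)\,\ell^{(r)}(x).\ } \tag{1.2}$$
The same formula holds for $N(s,\theta)$ with $C\ell^{(r)}$ replaced by $S\Psi_{\ell^{(r)}}$, evaluated at $w=p^{1/3}\theta$.

Taking $\lambda=1$ and $r=0$ gives $F_\beta$. Derivatives in λ at 1 give the law of every edge eigenvalue. If $z^q=1-\lambda$, multiplying (1.2) by $z^r$ and summing gives
$$\mathbb E\,z^{N(s)}=\tau^{1/(pq)}\eta\, C\ell,\qquad\text{where } Z\ell=z\ell,\quad \iota(\ell)=1. \tag{1.3}$$
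Dieng's substitution $\lambda=1-z^2$ is thus the case $q=2$ of the rule $\lambda=1-z^q$.

We have $\tau'/\tau=h$, where
$$h=v^2-xu^2-u^4 .$$
So the $pq$ functions $\tau^{1/(pq)}\eta_i\ell_j$ satisfy a closed linear system. Consequently, $F_\beta(p^{-2/3}x)$ satisfies a linear ODE of order at most $pq$ over the field $\mathbb Q(x,u_1,u_1')$.

The first new integer case reads as follows.

**Corollary 2.** With $u$ the Hastings–McLeod solution,
$$F_3(3^{-2/3}x)=F_2(x)^{1/6}\,e^{-\mu(x)/2}\,\big(f(x)+g(x)\big),$$
where $(f,g)$ is the unique solution of
$$3f'=-2ug,\qquad 9g''=(x+6u^2)g-4u'f$$
for which $f-1$, $g$ and $g'$ are $O(e^{-(2/3-o(1))x^{3/2}})$ as $x\to+\infty$.

### Method and inputs

We solve the Bloemendal–Virág equation by polynomial combinations of wave functions, as [BV] and [GIKM] do for β = 2, 4, 6. For $q>1$ the usual Lax pair must be replaced by one of rank $2q$. The idea that Painlevé equations have Lax pairs indexed by rational numbers is due to Rains [Ra1, Ra2], who obtained them from derived equivalences. We give an explicit construction that does not use his results. It is based on a form of the noncommutative Painlevé II Lax pair; compare [BCR].

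Besides the diffusion description of $N$ (§6) and the classical theory of irregular singular points [Si], we use two standard facts [AS, HM, CM].

**(P1)** For $\lambda\in[0,1]$, $u_\lambda$ has no real poles and $(u_\lambda,u_\lambda')$ depends continuously on λ. As $x\to+\infty$, both $u$ and $u'$ are $O(x^{1/4}e^{-\frac23x^{3/2}})$.

**(P2)** For $\lambda<1$ and $x\to-\infty$, we have $u=O(|x|^{-1/4})$, $u'=O(|x|^{1/4})$ and $|x|^{-1/2}h\to-\pi^{-1}\log(1-\lambda)$.

## 2. A Lax pair for each rational number

Let $R=\mathbb Q[\hbar,x,u,v]$, with the derivation
$$\delta\hbar=0,\qquad\delta x=\hbar,\qquad\delta u=v,\qquad\delta v=xu+2u^3 .$$
Give $w,u$ degree 1, give $x,v$ degree 2, and give $\hbar$ degree 3. Separately, call $u,v$ *odd* and $\hbar,x,w$ *even*. All modules are graded by degree and parity, all bases are homogeneous, and series in $1/w$ are taken degree by degree. Finitely generated graded projective $R$-modules are free.

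### 2.1 Lax modules

Let $\Theta\in\mathbb Q/\mathbb Z$ have exact denominator $q$, and put $\varepsilon=q\hbar$. A *Lax module of class* Θ is a free $R[w]$-module $M$ of rank $2q$, with even operators $a,T$ of degrees 2 and 1, satisfying
$$[a,r]=0,\quad [T,r]=q\,\delta r\quad(r\in R),\qquad [a,w]=\varepsilon,\qquad [T,w]=[T,a]=0$$
and the five conditions below. We write $b=a-w^2+x$.

**(L1)** $ba+h=\varepsilon K$ for an operator $K$ on $M$.

**(L2)** The module $\widehat M=M\otimes_{R[w]}R((1/w))$ is a direct sum $M_1\oplus M_2$ of submodules stable under $a$ and $T$. They are spanned by free $R[[1/w]]$-lattices of rank $q$, denoted $\Lambda_1^m$ $(m\in\mathbb Z)$ and $\Lambda_2^n$ $(n\in\Theta)$, with $w\Lambda_i^k=\Lambda_i^{k+1}$ and
$$(a-\varepsilon m/w)\Lambda_1^m\subset\Lambda_1^{m-2},\qquad T\Lambda_1^m\subset\Lambda_1^m,$$
$$(b-\varepsilon n/w)\Lambda_2^n\subset\Lambda_2^{n-2},\qquad (T+w)\Lambda_2^n\subset\Lambda_2^n .$$

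**(L3)** If $m\in\{0,-1\}$ and $m+n+2>0$, then $M+\Lambda_1^m+\Lambda_2^n=\widehat M$, and $V_{m,n}:=M\cap(\Lambda_1^m\oplus\Lambda_2^n)$ is $R$-free of rank $q(m+n+2)$.

**(L4)** An even element $e$ of degree 0 lies in $V_{0,n}$ for all $n>-2$. Modulo $(u,v)$, we have $ae=Te=0$, and $e$ freely generates the even parts of both $M$ and $\Lambda_1^0$.

**(L5)** Let a bar denote the specialization $\hbar=u=v=0$, $x=1$, with scalars extended to $\mathbb C$. Then $\bar M\cap\bar\Lambda_1^0=\mathbb Ce$.

In (L3) the quotient $M/V_{m,n}$ is $R$-free. Thus $V_{m,n}$ is a direct summand, and its formation commutes with specialization.

Write $\operatorname{ord}_i\varphi\le k$ if the $M_i$-component of φ lies in $\Lambda_i^k$, and set
$$D_{m,n}=(m+n+2)T+K+mw .$$
On $\Lambda_1^m$ we have $ba\equiv-\varepsilon mw$ modulo $\Lambda_1^m$. On $\Lambda_2^n$ we have $ba=b^2+(w^2-x)b+2\varepsilon w\equiv\varepsilon(n+2)w$ modulo $\Lambda_2^n$. Hence
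$$D_{m,n}\text{ preserves each of the conditions }\operatorname{ord}_1\le m\text{ and }\operatorname{ord}_2\le n. \tag{2.1}$$
Also
$$[K,w]=a+b,\qquad [K,a]=2wa. \tag{2.2}$$

For positive $\kappa\in\Theta$ put $V(\kappa)=V_{0,\kappa-2}$, equipped with the operator $D(\kappa)=\kappa T+K$. Put $W=\Lambda_1^0/\Lambda_1^{-1}$, equipped with $T$.

We will use the usual formal splitting. Suppose $\Pi=w^{-2}a$ preserves a lattice Λ and induces a projection on $\Lambda/w^{-1}\Lambda$. Then $\Pi^2-\Pi$ is nilpotent on each $\Lambda/w^{-k}\Lambda$, so
$$\Lambda=\{\varphi:\Pi^k\varphi\to0\}\oplus\{\varphi:(\Pi-1)^k\varphi\to0\}. \tag{2.3}$$
Both summands are submodules, because iterated commutators of Π with a scalar series tend to zero. They lift the kernel and the image of the projection. Their spans are stable under $a$, and also under $T$, which commutes with Π.

### 2.2 The class 0

Take the standard Lax pair:
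$$ae_1=u^2e_1-(wu+v)e_2,\qquad ae_2=(v-wu)e_1+(w^2-x-u^2)e_2,$$
$$Te_1=ue_2,\qquad Te_2=ue_1-we_2 .$$
Direct calculation gives $[T,a]=0$ and (L1), with
$$Ke_1=-ue_2,\qquad Ke_2=-ue_1+2we_2. \tag{2.4}$$
The summands in (2.3), for the lattice spanned by $e_1,e_2$, have generators
$$e_1+(u/w+v/w^2+\cdots)e_2,\qquad e_2+(-u/w+v/w^2+\cdots)e_1 .$$
These satisfy (L2) with $m=n=0$. Conditions (L3)–(L5) are immediate, with $e=e_1$.

### 2.3 The inductive step

Let $M$ be a Lax module of class Θ, and let $\kappa=p/q\in\Theta$ with $\kappa>1$. Put
$$n=\kappa-1,\qquad L=D(\kappa),\qquad\tilde\varepsilon=p\hbar .$$
Let ζ be a new even variable of degree 1. For $(f,g)\in M[\zeta]^2$ write $\gamma=g+(w+\zeta)f$. Define, coefficientwise in ζ,
$$\tilde M=\{(f,g):\ \operatorname{ord}_1f\le0,\ \ \operatorname{ord}_1g\le-1,\ \ \operatorname{ord}_2f\le n,\ \ \operatorname{ord}_2\gamma\le n-1\},$$
graded by $\deg(f,g)=\deg f=\deg g-1$. Put $\tilde a=\tilde\varepsilon\partial_\zeta+\mathcal A$ and $\tilde T=L+\mathcal B$, where
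$$\mathcal A=\begin{pmatrix}a&w-\zeta\\-(w+\zeta)a&\zeta^2-x-a\end{pmatrix},\qquad
\mathcal B=\begin{pmatrix}0&1\\a&-w-\zeta\end{pmatrix}.$$

**Proposition 3.** With ζ in the role of $w$, $(\tilde M,\tilde a,\tilde T)$ is a Lax module of class $-q/p$. There are isomorphisms, respecting operators and parity,
$$\tilde W\cong V(\kappa),\qquad \tilde V(1-1/\kappa)\cong V(\kappa-1). \tag{2.5}$$

*Proof.* **Step 1: identities.** Matrix multiplication gives
$$[\mathcal B,\mathcal A]=\begin{pmatrix}-2wa&-a-b\\(a+b)a+2w(w+\zeta)a&2wa\end{pmatrix},\qquad(\mathcal A-\zeta^2+x)\mathcal A=ba+\varepsilon\mathcal B .$$
By (2.2) and $[L,x]=\tilde\varepsilon$, the first identity yields $[L+\mathcal B,\mathcal A]=\tilde\varepsilon\,\partial_\zeta\mathcal B$. That is, $[\tilde T,\tilde a]=0$. The second shows that $\tilde b\tilde a+h=\tilde\varepsilon\tilde K$ for an operator $\tilde K$ on $M[\zeta]^2$. On pairs independent of ζ,
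$$\tilde K=\kappa^{-1}\tilde T-T+\partial_\zeta\mathcal A. \tag{2.6}$$

**Step 2: invariance of $\tilde M$.** Both operators preserve the two conditions on $\operatorname{ord}_1$, by (L2), (2.1) and the identities $L=D_{0,n-1}$, $L-w=D_{-1,n}$.

For $(\hat f,\hat g)=\tilde a(f,g)$ one finds
$$\hat f=\tilde\varepsilon f_\zeta+(b+\zeta^2-x)f+(w-\zeta)\gamma,\qquad \hat\gamma=\tilde\varepsilon(\gamma_\zeta-f)-bg. \tag{2.7}$$
Thus $\operatorname{ord}_2\hat f\le n$. In the $M_2$-component, modulo $\Lambda_2^{n-1}$,
$$bg\equiv\varepsilon(n+1)g/w\equiv-\tilde\varepsilon f .$$
Hence $\operatorname{ord}_2\hat\gamma\le n-1$.

The pair $\tilde T(f,g)$ has first component $D_{0,n}f-(T+w+\zeta)f+\gamma$, and its γ equals $L\gamma-bf$. These have the required orders by (L2) and (2.1).

**Step 3: freeness and lattices.** The module $\tilde M$ is the kernel of
$$\Phi:(V_{0,n}\oplus V_{-1,n+1})[\zeta]\to(\Lambda_2^{n+1}/\Lambda_2^{n-1})[\zeta],\qquad(f,g)\mapsto[\gamma].$$
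By (L3) for $(-1,n-1)$, the summand $V_{-1,n+1}[\zeta]$ already maps onto the target. So $\tilde M$ is free of rank $2(p+q)-2q=2p$. It is an $R$-direct summand of $M[\zeta]^2$, so Step 1 gives (L1).

Let $\tilde\Lambda$ be the kernel of Φ on power series in $1/\zeta$. Fix a basis of $\Lambda_2^n$, and let $c_{n+1},c_n$ extract the coefficients of orders $n+1,n$ in $M_2$. The equations for $\tilde\Lambda$ are
$$c_{n+1}(g+wf)=0,\qquad c_n(f)+\zeta^{-1}c_n(g+wf)=0 .$$
By (L3), the left sides define a map that is surjective modulo $\zeta^{-1}$. Hence $\tilde\Lambda$ is a free lattice with
$$\tilde\Lambda/\zeta^{-1}\tilde\Lambda=V_{0,n-1}\oplus V_{-1,n}.$$
Both summands have rank $p$, and $\zeta^{-2}\tilde a$ acts as $\operatorname{diag}(0,1)$. So (2.3) gives $\tilde\Lambda=\tilde\Lambda_1\oplus\tilde\Lambda_2$. On the span of $\tilde\Lambda_1$, $g$ has lower order in ζ than $f$. On the span of $\tilde\Lambda_2$, $f$ has lower order than $g$.

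**Step 4: (L2).** Let $(f,g)\in\tilde\Lambda_1$, so that $f=O(1)$ and $g=O(\zeta^{-1})$. Then $\hat f=O(1)$, and therefore $\hat g=O(\zeta^{-1})$. By (2.7),
$$(w+\zeta)\hat f=\tilde\varepsilon\big(g_\zeta+(w+\zeta)f_\zeta\big)-bg-\hat g=O(\zeta^{-1}).$$
So $\tilde a\tilde\Lambda_1\subset\zeta^{-2}\tilde\Lambda_1$.

Let $(f,g)\in\tilde\Lambda_2$. We have
$$\tilde b(f,g)=\big(\tilde\varepsilon f_\zeta+bf+(w-\zeta)\gamma,\ \ \tilde\varepsilon g_\zeta-a\gamma+\varepsilon f\big).$$
The second component is $O(1)$, so the first is $O(\zeta^{-1})$. This forces $\gamma=O(\zeta^{-2})$, whence $f=-g/\zeta+O(\zeta^{-2})$. The second component is therefore $-\varepsilon g/\zeta+O(\zeta^{-2})$, and $-\varepsilon=\tilde\varepsilon\cdot(-q/p)$.

The inclusions for $\tilde T$ and $\tilde T+\zeta$ are read from the two rows of $\mathcal B$. Thus (L2) holds with $\tilde\Lambda_1^0=\tilde\Lambda_1$ and $\tilde\Lambda_2^{-q/p}=\tilde\Lambda_2$.

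**Step 5: (L3).** It suffices to treat the two smallest lattices,
$$\tilde\Lambda_1\oplus\zeta^{-1}\tilde\Lambda_2\quad\text{and}\quad\zeta^{-1}\tilde\Lambda_1\oplus\tilde\Lambda_2,$$
since each enlargement then preserves the sum and raises the rank by $p$. Their intersections with $\tilde M$ are $V_{0,n-2}\oplus0$ and $0\oplus V_{-1,n-1}$. Both have the required rank $p-q$.

Let φ be a Laurent series in $\ker\Phi$, with polynomial part $\varphi_+$. Then $\Phi\varphi_+=-\Phi(\varphi-\varphi_+)$ is a constant lying in $\Lambda_2^n/\Lambda_2^{n-1}$. By (L3) for $(0,n-2)$, it equals $\Phi\varphi_0$ for a constant pair $\varphi_0\in V_{0,n-1}\oplus0$. Then $\varphi_+-\varphi_0$ lies in $\tilde M$, and it differs from φ by an element of the first lattice. For the second lattice, use (L3) for $(-1,n-1)$ to take $\varphi_0\in0\oplus V_{-1,n}$.

**Step 6: the remaining claims.** Take $\tilde e=(e,0)$. Modulo $(u,v)$, we have $Ke=0$, the even part of $V_{0,n}$ is generated by $e$, and $V_{-1,n+1}$ and $M_2$ have no even part. This gives (L4).

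After the specialization in (L5), $ba=0$, so $a$ vanishes on $\bar M_1$ and is injective on $\bar M_2$. The same holds for $\tilde a$. A polynomial pair in the specialized $\tilde\Lambda_1$ is therefore a constant $(f,0)$ with $af=0$. Then $f\in\bar M\cap\bar\Lambda_1^0=\mathbb Ce$, proving (L5).

Finally, Step 3 gives $\tilde W=V_{0,n-1}=V(\kappa)$, on which $\tilde T$ induces $L$. Step 5 gives $\tilde V(1-1/\kappa)=V(\kappa-1)\oplus0$. By (2.6), its operator sends $(f,0)$ to $((L-T)f,0)$. ∎

**The algorithm.** Let $M_0$ be the module of §2.2. For coprime $0<j<q$, define $M_{j/q}$ by applying Proposition 3 with $\kappa=q/(q-j)$ to the module of class $\kappa \bmod 1$. That class has denominator $q-j<q$, so the recursion terminates. This defines $M_\Theta$ for every $\Theta\in\mathbb Q/\mathbb Z$.

## 3. A spectral bound

**Lemma 4.** Let $\kappa=p/q>0$ and $M=M_{\kappa\bmod1}$. The eigenvalues of $T$ on the odd part of $\bar W$ lie in $[2-q,q-2]$. Those of $D(\kappa)$ on the odd part of $\bar V(\kappa)$ lie in $[2-p,p-2]$.

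These spaces have dimensions $q-1$ and $p-1$, so the respective assertions are empty when $q=1$ or $p=1$.

*Proof.* We prove the first assertion for an arbitrary Lax module. Let $U$ be the odd part of $\bar M$. It is a free $\mathbb C[w]$-module, on which $a,T$ are commuting $\mathbb C[w]$-linear maps with $ab=0$.

The characteristic polynomials of $T$ on $\ker a$ and of $T+w$ on $\ker b$ have coefficients in $\mathbb C[w]$. By (L2) these coefficients are bounded at infinity, hence constant. Let $\Sigma_1,\Sigma_2$ be the two sets of roots. Then $\Sigma_1$ is the spectrum to be bounded.

The support of $U$ as a $\mathbb C[w,a,T]$-module is the union of the curves
$$\{a=0,\ T=\alpha\}\quad(\alpha\in\Sigma_1),\qquad\{a=w^2-1,\ T=\alpha'-w\}\quad(\alpha'\in\Sigma_2).$$
Two of them meet exactly when they are of different types and $\alpha'=\alpha\pm1$.

*The support is connected.* Decompose $U$ according to the connected components. On $\bar M_1$ and $\bar M_2$ the projections are polynomials in $T$ and $T+w$ respectively, so the lattices decompose too. Consider a summand $U'$, with ranks $r_1,r_2$ in $\bar M_1,\bar M_2$.

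Choose adapted bases of $U$ and of the odd part of $\bar\Lambda_1^0\oplus\bar\Lambda_2^n$. Lift them modulo $\hbar^2$, keeping $u=v=0$ and $x=1$. If $G$ expresses the lattice basis in the module basis, the matrices of $a$ are related by
$$A_{\rm lat}=GA_{\rm mod}G^{-1}+\varepsilon G_wG^{-1}.$$
Blocks between different summands are $O(\hbar)$. Marking the $U'$ block by a prime, we obtain
$$\operatorname{tr}A'_{\rm lat}\equiv\operatorname{tr}A'_{\rm mod}+\varepsilon\,\partial_w\log\det G'\pmod{\hbar^2}.$$
Since $A_{\rm mod}$ is polynomial, the coefficient of $1/w$ gives $nr_2=\deg_w\det\bar G'$. Therefore $q$ divides $r_2$.

The numbers $r_2$ sum to $q$. If there were two components, one would have $r_2=0$ and $\deg_w\det\bar G'=0$. That summand and its lattice would define a vector bundle of degree zero and positive rank on $\mathbb P^1$. By Riemann–Roch it has a nonzero section. This is an odd element of $\bar M\cap\bar\Lambda_1^0$, contradicting (L5).

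By connectedness, $\Sigma_1$ is an arithmetic progression of step 2 with at most $q-1$ terms. At $\hbar=u=v=0$, the operator $T$ on $W$ has degree 1 over $\mathbb Q[x]$, while $x$ has degree 2. Hence $\Sigma_1=-\Sigma_1$, and the first assertion follows.

For $\kappa>1$, the second assertion is the first one for $\tilde M$, by (2.5). For $\kappa=1$ it is empty. For $\kappa<1$, the second isomorphism in (2.5) replaces $p/q$ by $p/(q-p)$, and we induct on $q$. ∎

## 4. Solutions of the Bloemendal–Virág equation

Fix $\kappa=p/q=\beta/2$ and $M=M_{\kappa\bmod1}$. Put $D=D(\kappa)$ and $\Lambda=\Lambda_1^0\oplus\Lambda_2^{\kappa-2}$.

Choose bases $\mathbf m,\mathbf v,\mathbf f,\mathbf g$, written as columns, of $M$, $V(\kappa)$, $\Lambda_1^0$, $\Lambda_2^{\kappa-2}$. By (L4), we may let $\mathbf m$ and $\mathbf v$ start with $e$, let $\mathbf f$ start with the $M_1$-component of $e$, and take all other basis elements odd. Truncate $\mathbf f,\mathbf g$ modulo $w^{-4}\Lambda$, so that they have Laurent polynomial coordinates in $\mathbf m$ and still form a basis of Λ. Define
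$$\begin{gathered}
a\mathbf m=A\mathbf m,\qquad T\mathbf m=B\mathbf m,\qquad D\mathbf v=P\mathbf v,\qquad \mathbf v=S\mathbf m,\qquad\mathbf f=J\mathbf m,\\
T\mathbf f\equiv Q\mathbf f\pmod{w^{-1}\Lambda},\qquad \mathbf v\equiv C\mathbf f\pmod{\Lambda_1^{-1}\oplus\Lambda_2^{\kappa-2}}.
\end{gathered}\tag{4.1}$$
Setting $\hbar=1$ gives the matrices of Theorem 1.

Now substitute $u=u_\lambda$, $v=u_\lambda'$, allowing $0\le\lambda\le1$. The system $q\Psi_w=A\Psi$, $q\Psi_x=B\Psi$ is compatible because $[T,a]=0$. A solution defines a map χ from $M$ to functions of $(x,w)$ by $\chi(\mathbf m)=\Psi$. It turns $a$ into $q\partial_w$, $T$ into $q\partial_x$, and $D$ into
$$p\partial_x+q\partial_w^2+(x-w^2)\partial_w+h/q .$$
If $p\eta'=-\eta P$, then $D(\eta\mathbf v)=0$. Hence $F=\tau^{1/(pq)}\eta S\Psi$ satisfies the rescaled Bloemendal–Virág equation
$$pF_x+qF_{ww}+(x-w^2)F_w=0. \tag{4.2}$$

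For large $|w|$ we use the coordinates $f=\chi(\mathbf f)$ and $g=\chi(\mathbf g)$. By (L2),
$$qf_w=O(w^{-2})(|f|+|g|),\qquad qg_w=\Big(w^2-x+\frac{q(\kappa-2)}w\Big)g+O(w^{-2})(|f|+|g|). \tag{4.3}$$

**Rescaling.** For large $|x|$, put $w=|x|^{1/2}y$ and divide each quantity of degree $d$ by $|x|^{d/2}$. By homogeneity, the $w$-equation becomes $q\hbar\Psi_y=A\Psi$. Here $A$ is evaluated at $\hbar=|x|^{-3/2}$, with $(w,x,u,v)$ replaced by
$$(y,\ \pm1,\ \hat u,\ \hat v),\qquad\hat u=u|x|^{-1/2},\quad\hat v=u'|x|^{-1}.$$
The rescaled version of (4.3) is uniform for bounded $(\hbar,\hat u,\hat v)$.

### Proof of Theorem 1(b)

**Step 1: definition of $Z$.** Fix $x$. By (L2), a formal fundamental solution at infinity has two blocks of $q$ columns. In the coordinates $(f,g)$, the first block is a power series in $1/w$ with leading term $(I,0)$. The second is a power series times $w^{\kappa-2}e^{(w^3/3-xw)/q}$.

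There are actual fundamental solutions $\Psi^{(k)}$ with this expansion in the sectors $|\arg w-(2k+1)\pi/6|<\pi/3$, locally uniformly and continuously in the parameters [Si]. Thus the solutions of polynomial growth at $+\infty$ form a $q$-dimensional space, parametrized by $\lim f$. All other solutions grow faster than $e^{cw^3}$ for some $c>0$. At $-\infty$, every solution has $f$ convergent and $g\to0$.

The $x$-equation for $(f,g)$ has coefficients $O(w)$, so changing $x$ alters growth by at most $e^{O(|w|)}$. It therefore preserves polynomial growth at $+\infty$. Moreover,
$$qf_x=Qf+O(w^{-1})(|f|+|g|),$$
so the limits of $f$ at $\pm\infty$ lie in $\mathcal L$. This defines $\Psi_\ell$ and $Z$.

**Step 2: $Z^q$ is scalar.** Write $\Psi^{(k-1)}=\Psi^{(k)}S_k$. The Stokes matrix $S_k$ is block unipotent with off-diagonal block $s_k$. It is upper triangular for even $k$ and lower triangular for odd $k$. The formal monodromy is $\Omega=\operatorname{diag}(I,\omega I)$, where $\omega=e^{2\pi i\kappa}$. All solutions are entire, so
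$$S_2S_1S_0=S_3^{-1}S_4^{-1}S_5^{-1}\Omega^{-1}.$$
The upper left block of this matrix represents $Z$. Comparing these blocks, and the lower right blocks of the inverses, gives
$$Z=I+s_2s_1=I+s_4s_5,\qquad I+s_1s_2=\omega(I+s_5s_4).$$
Hence $Z$ and $\omega Z$ have the same characteristic polynomial. Since ω is a primitive $q$-th root of unity, that polynomial is $X^q-c$ for some $c$. So $Z^q=cI$.

**Step 3: $c=1-\lambda$.** By continuity we may assume $\lambda<1$. The operator $Z$ does not depend on $x$, so we may compute it as $x\to-\infty$. Rescale. By (P2), $\hat u,\hat v\to0$, and $\hat h=h/x^2$ satisfies
$$\hat h/\hbar\to-\pi^{-1}\log(1-\lambda).$$

Regard $(\hbar,\hat u,\hat v)$ for the moment as independent small parameters. At $\hbar=0$, (L1) says $A^2-(1+y^2)A+\hat h=0$. So $A$ is diagonalizable for real $y$, with two separated eigenvalues of multiplicity $q$. The smaller is $(\hat h+O(\hat h^2))/(1+y^2)$.

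Choose a frame along the real axis, smooth in $\arctan y$ and in the parameters, which at $\hbar=0$ is adapted to these eigenspaces. By (4.3) and connectedness of $GL_q(\mathbb C)$, we can make it equal to $(I+O(y^{-4}))(\mathbf f,\mathbf g)$ at both ends. Taylor expansion in ħ shows that, along our solution,
$$qf_y=\frac{\big(\hat h/\hbar+H(y)+o(1)\big)f+O(1)g}{1+y^2},\qquad q\hbar g_y=(1+y^2+o(1))g+O(\hbar)f .$$
The errors are uniform in $y$. The matrix $H$ is bounded and independent of λ.

If $|g|>C_0\hbar|f|$ at one point, with $C_0$ a large constant, this inequality persists to the right and $g$ grows faster than any polynomial. So $|g|\le C_0\hbar|f|$ everywhere for $\Psi_\ell$. The transport of $f$ from $+\infty$ to $-\infty$ therefore converges to
$$\exp\Big(\frac{\log(1-\lambda)}{q\pi}\int_{\mathbb R}\frac{dy}{1+y^2}\Big)Z_0=(1-\lambda)^{1/q}Z_0,$$
with $Z_0$ independent of λ. Thus $c=(1-\lambda)c_0$ for a constant $c_0$.

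At $\lambda=0$, (L4) provides the constant solution $\Psi=(1,0,\dots,0)^{\mathsf T}$. There $Z$ has eigenvalue 1, so $c_0=1$. ∎

## 5. Estimates as x → +∞

Put $E=\exp(\frac23x^{3/2})$, and write $X\lesssim Y$ for $X\le YE^{o(1)}$. Powers of $x$ are negligible in this notation. We work in rescaled variables. By (P1),
$$\rho:=|\hat u|+|\hat v|=o(E^{-1}).$$
Each system has one even coordinate, the first. By parity and (L4), the first row and first column of its matrix vanish at $u=v=0$.

### Proof of Theorem 1(a)

In the variable $t=\log E$, the systems for $\eta^{\mathsf T}$ and for ℓ both have the form
$$\dot Y_{\rm ev}=O(e^{-t})|Y|,\qquad\dot Y_{\rm odd}=(\Gamma+o(1))Y_{\rm odd}+O(e^{-t})Y_{\rm ev}.$$
By Lemma 4, the spectrum of Γ lies in $[-1+2/k,\,1-2/k]$, where $k=p$ or $k=q$ respectively. So for some $c>0$, the propagator of the odd block between $t$ and $t'$ is $O(e^{(1-c)|t-t'|})$.

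Write both equations as integral equations from $t=\infty$, with limiting value $(1,0,\dots,0)$. They define a contraction in the supremum norm on a sufficiently distant half-line. The fixed point is $(1,0,\dots,0)+O(e^{-t})$. Any solution with $|Y-(1,0,\dots,0)|\lesssim E^{-1}$ satisfies the same integral equations. This proves existence and uniqueness of η.

Every $\ell\in\mathcal L$ satisfies
$$|\ell|\lesssim E^{\max(0,\,1-2/q)}. \tag{5.1}$$
So $\dot\ell_1$ is integrable and $\iota(\ell)$ exists. The fixed point above shows also that $\iota\ne0$. ∎

From now on η is this solution, and $F_\ell=\tau^{1/(pq)}\eta S\Psi_\ell$. By §4, $F_\ell$ extends continuously to $\mathbb R\times[-\infty,\infty]$, with
$$F_\ell(x,+\infty)=\tau^{1/(pq)}\eta C\ell,\qquad F_\ell(x,-\infty)=F_{Z\ell}(x,+\infty). \tag{5.2}$$

**Lemma 5.** As $x\to+\infty$,
$$\sup_{w\in\mathbb R}|F_\ell(x,w)|\lesssim1,\qquad\sup_{w\ge0}|F_\ell(x,w)-\iota(\ell)|\to0 .$$

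*Proof.* Fix a large $y_0$. Use the coordinates $(f,g)$ for $|y|\ge y_0$, and the basis $\mathbf m$ for $|y|\le y_0$. Multiply every odd coordinate by
$$\sigma(y)=E^{2/q-1}\exp\Big(-\frac1{q\hbar}\int_y^\infty(1-r^2)_+\,dr\Big).$$
This weight is nondecreasing, is constant on each side of $[-1,1]$, and satisfies
$$E^{-1}\le\sigma\le E,\qquad\sigma(0)=E^{1/q-1}.$$
Since $\rho\,\sigma^{\pm1}=o(1)$, the weighted couplings between even and odd coordinates still tend to zero. The weighted changes of coordinates at $\pm y_0$ and their inverses stay bounded.

Let $Y$ be the weighted solution. By (5.1) and the convergence of $\ell_1$, we have $|Y(+\infty)|\lesssim1$. We follow $Y$ to the left.

*On $[y_0,\infty)$.* The weighted system has the form
$$q\hbar f_y=O(y^{-2})|Y|,\qquad q\hbar g_y=(y^2+O(1))g+O(y^{-2})|Y|,$$
uniformly in $x$. As in §4, polynomial growth forces $|g|\le|f|$. So $|Y|$ increases by a factor at most $\exp(O(1/(\hbar y_0)))$.

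*On $[-y_0,y_0]$.* The matrix of the weighted system converges uniformly to a block diagonal matrix. Its even block is zero. Its odd block is $\bar A_{\rm odd}(y)+(1-y^2)_+$. By (L1), the eigenvalues of $\bar A$ are $0$ and $y^2-1$, so all limiting eigenvalues are nonnegative.

Given $\alpha>0$, cut the interval into finitely many pieces, each with a Hermitian norm in which the limiting matrix has real part at least $-\alpha$. This bounds the leftward growth by $O(e^{O(\alpha)/\hbar})$. Since α is arbitrary, the growth is $e^{o(1/\hbar)}$.

*On $(-\infty,-y_0]$.* The term $(y^2+O(1))g$ is dissipative to the left. The growth is again at most $\exp(O(1/(\hbar y_0)))$.

Thus $|Y|\le E^{O(1/y_0)+o(1)}$. Because $y_0$ is arbitrary and $F_\ell$ does not depend on it, we may absorb this factor in $\lesssim$. The unweighted solution on $[y,\infty)$ is then $\lesssim\max(1,1/\sigma(y))$.

The derivative of the even coordinate is $O(\rho\hbar^{-1}(1+y^2)^{-1})$ times the size of the unweighted solution. Its jumps at $\pm y_0$ are $O(\rho)$ times that size. Also, by part (a) and $\tau-1\lesssim E^{-2}$ in absolute value, $F_\ell$ differs from the even coordinate by $\lesssim E^{-1}$ times that size. Hence
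$$|F_\ell(x,x^{1/2}y)-\ell_1(x)|\lesssim E^{-1}\max(1,1/\sigma(y)).$$
The right side is at most 1 for all $y$, and at most $E^{-1/q}$ for $y\ge0$. ∎

## 6. Identification of the probabilities

We use the following result ([RRV, §3], [BV, §4]). Run the diffusion
$$dX_r=(r-X_r^2)\,dr+\tfrac2{\sqrt\beta}\,dB_r,\qquad X_s=\theta\in(-\infty,+\infty],$$
restarting it from $+\infty$ whenever it explodes to $-\infty$. The total number $N$ of explosions has the law of $N(s,\theta)$.

**Lemma 6.** All exponential moments of $N$ are finite. Moreover, $\mathbb P(X_t<0)\le e^{-ct^{3/2}}$ for some $c>0$ and all large $t$.

*Proof.* For a time interval $I$, let $\vartheta(I)$ be the supremum, over starting times in $I$, of the probability that the diffusion started from $+\infty$ explodes within $I$. By the strong Markov property, given the past, there are more than $k$ explosions in $I$ with probability at most $\vartheta(I)^k$.

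The number $\vartheta(I)$ is small for short intervals in a fixed compact set. For $I=[t,\infty)$ it is at most $1-F_\beta(t)$. So $[s,\infty)$ can be cut into finitely many intervals with arbitrarily small ϑ. This proves the first claim.

For the second, work on $[t/2,t]$. Put $X=\sqrt t\,y$ and measure time in units of $t^{-1/2}$. The drift of $y$ is $r/t-y^2$, where $r/t\in[\frac12,1]$. Outside an event of probability $e^{-ct^{3/2}}$, the noise oscillates by at most $\frac15$ on every unit interval. On this good event:

- A path that is ever at or above $\frac12$ stays positive afterwards, since the drift is at least $\frac14$ on $[0,\frac12]$.
- A path at or below $-2$ explodes within one unit, since $\int_{9/5}^\infty(y^2-1)^{-1}dy<1$. It then restarts above $\frac12$.

It remains to bound the probability that $-2\sqrt t<X_r<\sqrt t/2$ throughout $[t/2,t-1]$. In this region $Y=X+\sqrt r$ has drift $(\sqrt r-X)Y+1/(2\sqrt r)$, and $\sqrt r-X\ge\nu:=\sqrt t/5$.

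Let $\psi=(1+\xi)^{-1/2}$, where $\xi=\beta\nu Y^2/8$. The generator applied to ψ is at most
$$\Big(-\frac\nu4\cdot\frac{1+2\xi+4\xi^2}{(1+\xi)^2}+o(1)\Big)\psi\le-\frac\nu5\,\psi .$$
In the region, $t^{-1}\le\psi\le1$ for large $t$. The probability is therefore at most $t\exp(-\frac\nu5(\frac t2-1))$. ∎

### Proof of Theorem 1(c)

Let $N_t$ count the explosions up to time $t$, and consider
$$F_{Z^{N_t}\ell}\big(p^{2/3}t,\ p^{1/3}X_t\big).$$
By (4.2) and Itô's formula, this is a local martingale between explosions. By (5.2) it is continuous across them. On a bounded time interval it is dominated by a constant times $(1+\|Z\|)^N$, so it is a martingale by Lemma 6.

Let $t\to\infty$. By Lemmas 5 and 6 and Cauchy–Schwarz, the event $X_t<0$ contributes at most $e^{o(t^{3/2})-ct^{3/2}/2}$ to its expectation. On the complementary event we use the uniform limit in Lemma 5. We obtain
$$F_\ell(p^{2/3}s,p^{1/3}\theta)=\mathbb E\,\iota\big(Z^{N(s,\theta)}\ell\big). \tag{6.1}$$

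Since $Z^q=(1-\lambda)I$, part (c) follows from (6.1) and (5.2) once we show that the functionals $\iota,\iota Z,\dots,\iota Z^{q-1}$ are independent. Note that $Z-I$ is invertible, because $\lambda>0$.

Suppose they all vanish on some $\ell\ne0$. Then $F_\ell\equiv0$ by (6.1). Choose $\ell^*$ with $\iota(\ell^*)\neq0$, and fix $x$ so large that $F_{\ell^*}(x,+\infty)\ne0$.

At this $x$, regard $M$ as a differential module $\mathcal M$ over $\mathbb C(w)$, with derivation $a/q$. Let $\mathcal N$ be the differential submodule generated by $\eta(x)\mathbf v$. The solution $\Psi_\ell$ annihilates $\mathcal N$.

Formally at infinity, $\mathcal M$ is a sum of $q$ trivial rank-one modules and $q$ rank-one modules of type $w^\kappa e^{(w^3/3-xw)/q}$. Suppose $\mathcal N$ contains $r_2$ of the latter. Its Wronskian is single-valued, since the solutions of $\mathcal M$ are entire. Hence $r_2\kappa\in\mathbb Z$, and $r_2$ is $0$ or $q$.

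If $r_2=q$, then $\mathcal M/\mathcal N$ is regular at infinity. So $\Psi_\ell$ is entire with polynomial growth in all directions, hence polynomial. Then $J\Psi_\ell$ has the same limit at both ends of the real axis. This gives $Z\ell=\ell$, a contradiction.

If $r_2=0$, then $\mathcal N$ is regular at infinity. For every $\ell'\in\mathcal L$, the function $F_{\ell'}(x,\cdot)$ is then a polynomial bounded on $\mathbb R$, hence constant. By (5.2), $F_{(Z-I)\ell'}(x,+\infty)=0$. Taking $\ell'=(Z-I)^{-1}\ell^*$ gives a contradiction.

This completes the proof of Theorem 1. ∎

## 7. Examples

**Even β.** Here $M=M_0$, $Q=0$ and $\ell=1$. The matrix $P$ is computed from (2.2) and (2.4). For β = 2, formula (1.3) gives $\mathbb Ez^N=\tau$. For β = 4, the basis $e_1,e_2$ gives $P=\begin{pmatrix}0&u\\u&0\end{pmatrix}$, and we recover Dieng's formula $\mathbb Ez^N=\tau^{1/2}\cosh(\mu/2)$.

For β = 6, take the basis $e_1,e_2,e_3$ with $e_3=we_2-ue_1$. Then
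$$P=\begin{pmatrix}0&2u&0\\u&0&-1\\-v&-x-4u^2&0\end{pmatrix},\qquad \mathbb Ez^N=\tau^{1/3}\eta_1 .$$
The substitution $(\phi_0,\phi_1,\phi_2)=(\eta_1-u\eta_3,\,-2\eta_3,\,\eta_2)$ turns $3\eta'=-\eta P$ into the linear system of [Li].

**Odd β.** Here $M=M_{1/2}$, the transform of $M_0$ with $\kappa=2$. By (2.5), $Q=\begin{pmatrix}0&u\\u&0\end{pmatrix}$. The solutions with $\iota(\ell)=1$ are
$$\ell=\Big(\cosh\frac\mu2-c\sinh\frac\mu2,\ \ c\cosh\frac\mu2-\sinh\frac\mu2\Big)^{\mathsf T},\qquad c\in\mathbb C. \tag{7.1}$$
For β = 1 we have $\eta=1$ and $C=(1,0)$. Comparing (1.3) with (1.1) shows that the eigenvector with $Z\ell=z\ell$ has $c=\sqrt{(1-z)/(1+z)}$. The operator $Z$ depends only on $M$. So this same explicit vector serves in (1.3) for every odd β.

**Proof of Corollary 2.** For β = 3, the space $V(3/2)$ consists of the ζ-independent pairs in $M_{1/2}$. It has basis $(e_1,0)$, $(0,e_2)$, $(e_2,-e_3)$. By (2.6), in terms of the operators of $M_0$,
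$$D(f,g)=\big((3T+2K)f+g,\ \ (3T+2K-2w)g+af\big).$$
This gives
$$P=\begin{pmatrix}0&-v&u\\0&0&1\\2u&x+4u^2&0\end{pmatrix},\qquad C=\begin{pmatrix}1&0\\0&0\\0&1\end{pmatrix}.$$
At $z=0$, (7.1) is $\ell=e^{-\mu/2}(1,1)^{\mathsf T}$. Hence
$$F_3(3^{-2/3}x)=\tau^{1/6}e^{-\mu/2}(\eta_1+\eta_3).$$
Eliminating $\eta_2=-3\eta_3'-u\eta_1$ from $3\eta'=-\eta P$ gives the stated equations for $(f,g)=(\eta_1,\eta_3)$. ∎

As a check, inserting the expansion of $\mathrm{Ai}$ into Corollary 2 gives
$$1-F_3(3^{-2/3}x)\sim\frac{x^{-9/4}}{32\sqrt\pi}\,e^{-\frac23x^{3/2}} .$$
This agrees, including the constant, with the right tail predicted by Borot and Nadal [BN].
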